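\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\newcommand\R{\mathbb{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\dd{\,\mathrm{d}}

\title{Conserved Charges and Uniqueness of Weak Solutions\\ for the Energy Critical Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a distributional solution of bounded energy of the defocusing energy critical wave equation is determined by its Cauchy data, in $\R^n$ for every $n\ge3$ and in smooth bounded domains of $\R^3$. We assume no continuity in time, no Strichartz bound and no energy inequality. For the focusing equation in $\R^3$ we prove uniqueness of continuous solutions, and uniqueness of weak solutions below a sharp threshold. The proof shows that charges defined by the flow, analogous to Harrivel's corrected Noether charges, remain conserved along weak solutions. The same argument shows that, for Hamiltonian equations with a $C^2$ energy, Lipschitz well-posedness in the energy space implies unconditional uniqueness.
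\end{abstract}

\section*{Introduction}

This paper concerns the wave or Klein--Gordon equation with an energy critical interaction
\begin{equation}\label{K}\tag{$K_\lambda$}
(\Box+m^2)\varphi+\lambda|\varphi|^{p-1}\varphi=0,\qquad p=\frac{n+2}{n-2}.
\end{equation}
Here $\Box=\partial_t^2-\Delta$, $\lambda\in\R$, and $\varphi$ is a real function on $I\times\Omega$, with $I$ a compact interval. We work in one of three settings:
\begin{itemize}
\item[(A)] $\Omega=\R^n$ with $3\le n\le6$, and $m\ge0$;
\item[(B)] $\Omega\subset\R^3$ is a smooth bounded domain, with Dirichlet conditions, and $m=0$;
\item[(C)] $\Omega=\R^n$ with $n\ge7$, and $m=0$.
\end{itemize}
The energy space $\cE$ is the completion of $C_c^\infty(\Omega)^2$ for the norm
$\|(u,v)\|_\cE^2=\int_\Omega(|\nabla u|^2+m^2u^2+v^2)$. We write $\Phi=(\varphi,\partial_t\varphi)$. A \emph{weak solution} is a solution in the sense of distributions with $\Phi\in L^\infty(I;\cE)$. After a change on a null set of times $\Phi$ is weakly continuous, so it has Cauchy data at each time.

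For $\lambda>0$ and any power $p>1$, weak solutions were constructed by compactness by Segal, Lions and Strauss \cite{Se,Li,St}, and their uniqueness has been in question since then. Ginibre and Velo \cite{GV} proved it in $\R^n$ below the critical power. At the critical power there is a global \emph{strong} solution, which is continuous in $\cE$ and has finite Strichartz norms on bounded intervals. It is unique among strong solutions \cite{SS,Ka,BLP}. The problem is whether other weak solutions exist.

When $\lambda=0$ the answer comes from a conservation law. If $(\Box+m^2)\psi=0$, the charge
\[
\cI_{\psi,s}(\varphi)=\int_\Omega(\varphi\,\partial_t\psi-\psi\,\partial_t\varphi)(s,x)\dd x
\]
does not depend on $s$, and these charges determine $\Phi(s)$. Harrivel \cite{Ha} showed how to restore this law in the presence of an interaction. He adds to $\cI_{\psi,s}$ a series of counter-terms, indexed by planar trees and depending only on the Cauchy data at time $s$. He treats a quadratic interaction and fields in an algebra $H^q$, $q>n/2$. We show that analogous charges, defined by the flow, can be differentiated along an arbitrary weak solution of \eqref{K}, and obtain the following result.

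\begin{main}
Let $\varphi$ be a weak solution of \eqref{K} on $I$.
\begin{enumerate}
\item[(i)] If $\lambda>0$, then in each of the settings \textup{(A), (B), (C)} $\varphi$ is a strong solution. In particular it is determined by its Cauchy data at one time, $\Phi\in C(I;\cE)$, and the energy is conserved.
\item[(ii)] In the settings \textup{(A)} and \textup{(B)}, the same conclusion holds for every real $\lambda$ if $\Phi\in C(I;\cE)$.
\item[(iii)] Let $\Omega=\R^3$, $m=0$, $\lambda=-1$ and $W(x)=(1+|x|^2/3)^{-1/2}$. The same conclusion holds if
\[
\sup_{t\in I}\Big(\|\nabla\varphi(t)\|_{L^2}^2+\tfrac12\|\partial_t\varphi(t)\|_{L^2}^2\Big)<\|\nabla W\|_{L^2}^2 .
\]
Uniqueness fails if the right hand side is replaced by any larger number.
\end{enumerate}
\end{main}

The closest earlier results are the following. For $n\ge4$, uniqueness in $C(I;\cE)$ is due to Planchon \cite{Pl} and, in high dimensions, to Bulut, Czubak, Li, Pavlovi\'c and Zhang \cite{BCLPZ}. That approach uses the endpoint Strichartz estimate, which fails for $n=3$. Struwe \cite{Str} proved that a sufficiently regular solution is unique among the weak solutions that satisfy the energy inequality. Masmoudi and Planchon \cite{MP} proved uniqueness in $\R^3$ under local energy inequalities. In bounded domains, the possible gap between weak and strong solutions is an obstacle in the theory of attractors \cite{KSZ}. To our knowledge, (ii) was open for $n=3$, and (i) was open for large data in every dimension. We prove nothing about supercritical powers.

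In the settings (A) and (B) the proof uses only the Hamiltonian structure and Lipschitz dependence on the data. We therefore give it in an abstract form, Theorem \ref{abstract}, which also applies to Schr\"odinger equations. We borrow three known devices. Comparing a curve with a Lipschitz flow through its instantaneous error is Bressan's method for conservation laws \cite{Br}. The duality between strong and weak norms for symplectic maps is familiar in Hamiltonian PDE \cite{Ku}. The setting (C) needs a separate local argument, which uses Strichartz estimates on time intervals adapted to the frequency, as in \cite{BC,KTz}.

Section 1 describes the first counter-term and fixes the function spaces. Section 2 sums the counter-terms over planar trees and states the abstract theorem. Section 3 contains the proofs, except for the setting (C), which is treated in the appendix.

\section{Charges in the Energy Space: First Steps}

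Until the appendix we are in the setting (A) or (B).

\subsection{The free case: $\lambda=0$}

For $z=(u,v)$ and $\zeta=(a,b)$ put
\[
\omega(z,\zeta)=\int_\Omega(ub-va)\dd x .
\]
Let $\psi$ be the free solution with data $\zeta\in C_c^\infty(\Omega)^2$ at time $0$, and let $\Psi=(\psi,\partial_t\psi)$. Then $\cI_{\psi,s}(\varphi)=\omega(\Phi(s),\Psi(s))$. If $(\Box+m^2)\varphi=F$, integration by parts gives
\begin{equation}\label{green}
\cI_{\psi,0}(\varphi)=\cI_{\psi,s}(\varphi)+\int_0^s\!\!\int_\Omega\psi F\dd x\dd t .
\end{equation}
For $F=0$ this recovers $\omega(\Phi(0),\zeta)$ from $\Phi(s)$ for every $\zeta$, and uniqueness follows.

\subsection{The first counter-term}

Take $n=3$, so that $F=-\lambda\varphi^5$. The last term of \eqref{green} makes sense for a weak solution, because $\varphi(t)\in L^6$. However, it involves $\varphi$ at all intermediate times. The first counter-term replaces $\varphi$ there by the free solution $v_\circ$ with data $\Phi(s)$ at time $s$:
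\[
\cI_{\psi,s}(\varphi)-\lambda\int_0^s\!\!\int_\Omega\psi\,v_\circ^5\dd x\dd t .
\]
This expression depends only on $\Phi(s)$, and $v_\circ$ satisfies Strichartz estimates whether or not $\varphi$ does. The higher counter-terms share this property. The difficulty is to differentiate them in $s$, since $s\mapsto\Phi(s)$ is differentiable only in a norm one derivative weaker than that of $\cE$.

\subsection{Function spaces and strong solutions}

Put $f(u)=\lambda|u|^{p-1}u$ and
\[
E(u,v)=\frac12\|(u,v)\|_\cE^2+\frac{\lambda}{p+1}\int_\Omega|u|^{p+1}\dd x .
\]
Since $p+1=2n/(n-2)>2$, the Sobolev inequality shows that $E$ is of class $C^2$ on $\cE$ and that $E'$ is bounded on bounded sets. Testing \eqref{K} shows that a weak solution satisfies
\begin{equation}\label{H}\tag{$H$}
\omega(\Phi(t)-\Phi(s),\zeta)=\int_s^tE'(\Phi(\sigma))\,\zeta\dd\sigma
\end{equation}
for $s,t\in I$ and $\zeta\in C_c^\infty(\Omega)^2$. Taking $\zeta=(0,b)$ gives
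\begin{equation}\label{L2}
\|\varphi(t)-\varphi(s)\|_{L^2}\le|t-s|\sup_I\|\partial_t\varphi\|_{L^2}.
\end{equation}
These facts hold in the setting (C) as well.

For an interval $J$ let
$\|u\|_J=\|u\|_{L^p(J;L^{2p})}+\sup_J\|(u,\partial_tu)\|_\cE$.
We use the Strichartz estimate
\begin{equation}\label{strich}
\|u\|_J\le C_S\Big(\|(u,\partial_tu)(t_0)\|_\cE+\|(\Box+m^2)u\|_{L^1(J;L^2)}\Big),
\qquad t_0\in J,\ |J|\le2 .
\end{equation}
In the setting (A) it is contained in \cite{KT}, the mass term being treated as a source. In the setting (B) it is due to Burq, Lebeau and Planchon \cite{BLP}. A \emph{strong solution} is a solution with $\Phi$ continuous in $\cE$ and $\varphi\in L^p_{\rm loc}L^{2p}$. Strong solutions conserve $E$.

\begin{deff}
A \emph{flow} on a Hilbert space $\cH$ assigns to each $z\in\cH$ an open interval $D(z)\ni0$ and a norm continuous curve $t\mapsto S(t)z$ on $D(z)$, such that
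\[
S(0)z=z,\qquad D(S(t)z)=D(z)-t,\qquad S(s)S(t)z=S(s+t)z .
\]
A curve $\Phi$ is an \emph{orbit} on an interval $J$ if $t-s\in D(\Phi(s))$ and $\Phi(t)=S(t-s)\Phi(s)$ for all $s,t\in J$. The flow is \emph{Lipschitz} if for each $z_*\in\cH$ there are $r,\tau,\Lambda>0$ such that, for $z,z'$ in the open ball $B(z_*,r)$, we have $[-\tau,\tau]\subset D(z)$ and
\begin{equation}\label{lip}
\|S(t)z-S(t)z'\|\le\Lambda\|z-z'\|\qquad(|t|\le\tau).
\end{equation}
\end{deff}

By \eqref{lip} and the continuity of orbits, a Lipschitz flow satisfies
\begin{equation}\label{cont}
S(t_k)z_k\to z_*\quad\text{whenever } t_k\to0\text{ and }z_k\to z_* .
\end{equation}
The next statement is the usual local theory.

\begin{prop}\label{local}
The maximal strong solutions of \eqref{K} form a Lipschitz flow on $\cE$.
\end{prop}

\begin{proof}
H\"older's inequality gives
\[
\|f(u)-f(v)\|_{L^1L^2}\le p|\lambda|\big(\|u\|_{L^pL^{2p}}+\|v\|_{L^pL^{2p}}\big)^{p-1}\|u-v\|_{L^pL^{2p}} .
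\]
Fix $\eta>0$ with $C_Sp|\lambda|(4\eta)^{p-1}\le1/2$. Choose $\tau\le1$ so that the free solution with data $z_*$ has norm at most $\eta/2$ in $L^p([-\tau,\tau];L^{2p})$, and put $r=\eta/(2C_S)$. For $z\in B(z_*,r)$, Duhamel's formula defines a contraction of the ball of radius $2\eta$ in this space. Its fixed points satisfy \eqref{lip} with $\Lambda=2C_S$, by \eqref{strich}. The same inequalities on short intervals give uniqueness among strong solutions. Strong solutions can be concatenated and translated in time, which gives the flow property.
\end{proof}

\section{Planar Trees and Their Sum}

Let $n=3$ for the moment. Let $T(5)$ be the set of planar rooted trees in which every vertex has $0$ or $5$ children, and let $|b|$ be the number of internal vertices of $b$. Every tree other than the one-vertex tree $\circ$ is obtained by joining five trees $b_1,\dots,b_5$ to a new root.

Fix $s\in[-1,1]$ and $z\in\cE$. Let $v_\circ$ be the free solution with data $z$ at time $s$. For $b\ne\circ$ define $v_b$ by
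\[
(\Box+m^2)v_b=v_{b_1}\cdots v_{b_5},\qquad(v_b,\partial_tv_b)(s)=0 .
\]
By \eqref{strich} and induction, $\|v_b\|_{[-1,1]}\le C_S^{|b|}(C_S\|z\|_\cE)^{4|b|+1}$. There are at most $2^{5k+1}$ trees with $|b|=k$. So if $32|\lambda|C_S^5\|z\|_\cE^4<1$, the series $\sum_b(-\lambda)^{|b|}v_b$ converges to the strong solution with data $z$ at time $s$. Applying \eqref{green} to each term, we get
\begin{equation}\label{series}
\omega(z,\Psi(s))+\sum_{b\neq\circ}(-\lambda)^{|b|}\int_0^s\!\!\int_\Omega\psi\,v_{b_1}\cdots v_{b_5}\dd x\dd t=\omega(S(-s)z,\zeta).
\end{equation}
The left hand side is the quintic version of the series of \cite{Ha}. The right hand side needs neither small data nor a polynomial interaction, so we take it as the definition of the corrected charge:
\[
\cQ_{\zeta,s}(z)=\omega(S(-s)z,\zeta).
\]
It is conserved along strong solutions by construction. We have to show that it is conserved along weak ones, and we do so in the following generality.

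\begin{deff}
A \emph{Hamiltonian system} $(\cH,\omega,E)$ consists of
\begin{itemize}
\item a separable real Hilbert space $\cH$;
\item a continuous antisymmetric bilinear form $\omega$ on $\cH$, such that $\omega(z,\cdot)=0$ implies $z=0$;
\item a function $E\in C^2(\cH)$ such that $E'$ is bounded on bounded sets.
\end{itemize}
A \emph{weak solution} is a weakly continuous curve $\Phi:I\to\cH$ satisfying \eqref{H} for all $\zeta\in\cH$. A \emph{flow of the system} is a flow whose orbits are weak solutions.
\end{deff}

\begin{theorem}\label{abstract}
Let $S$ be a Lipschitz flow of a Hamiltonian system, and let $\Phi$ be a weak solution on a compact interval $I$.
\begin{enumerate}
\item[(i)] If $\Phi$ is norm continuous at one time $t_0$, it is an orbit on a neighbourhood of $t_0$ in $I$. If $\Phi\in C(I;\cH)$, it is an orbit on $I$.
\item[(ii)] Suppose that no orbit blows up along $\Phi$, in the following sense:
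\begin{equation}\label{N}\tag{$N$}
\begin{gathered}
\text{if $t_1,c\in I$ and $\Phi$ is an orbit from $t_1$ (included) to $c$ (excluded),}\\
\text{then }c-t_1\in D(\Phi(t_1)).
\end{gathered}
\end{equation}
Then $\Phi$ is an orbit on $I$. In particular, if $D(z)=\R$ for all $z$, every weak solution is an orbit.
\end{enumerate}
\end{theorem}

The auxiliary space used to construct $S$ does not appear in this statement. Here is an application in which that space is much more elaborate than $L^pL^{2p}$.

\begin{cor}
Let $M$ be the standard torus $\mathbb T^3$ or the round sphere $\mathbb S^3$. A solution $u\in C(I;H^1(M))$ of $i\partial_tu+\Delta u=\lambda|u|^4u$ is determined by its value at one time. If $\lambda>0$, the same is true in $L^\infty(I;H^1(M))$.
\end{cor}

\begin{proof}
Take $\cH=H^1(M;\mathbb C)$, $\omega(u,\zeta)=\operatorname{Re}\int iu\bar\zeta$ and $E(u)=\int(\frac12|\nabla u|^2+\frac\lambda6|u|^6)$. For data near any given point of $H^1$, the papers \cite{HTT,He} construct solutions on a common time interval. These solutions are unique in an auxiliary space and depend on the data in a Lipschitz way in $C_tH^1$. Their maximal extensions form a Lipschitz flow. For $\lambda>0$ they are global \cite{IP,PTW}. Now apply Theorem \ref{abstract}.
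\end{proof}

The case of continuous solutions on $\mathbb T^3$ is a theorem of Chen and Holmer \cite{CH}, who used the Gross--Pitaevskii hierarchy.

\section{Proof of the theorems}

A weakly continuous curve on a compact interval is bounded. It is strongly measurable because $\cH$ is separable. Hence Lebesgue's differentiation theorem holds in norm for such a curve, and also for its image under $E'$. Put
\[
|z|_-=\sup_{\|\zeta\|\le1}|\omega(z,\zeta)| .
\]
For the wave equation this is the norm of $L^2\times H^{-1}$. By \eqref{H}, weak solutions are Lipschitz in time for $|\cdot|_-$.

\subsection{Symplectic calculations}

We first show that the flow is also Lipschitz for $|\cdot|_-$. Let $Z$ be an orbit on a compact interval $J$. A \emph{linearized solution} along $Z$ is a weakly continuous curve $Y:J\to\cH$ such that
\begin{equation}\label{lin}
\omega(Y(t)-Y(s),\zeta)=\int_s^tE''(Z(\sigma))\big(Y(\sigma),\zeta\big)\dd\sigma\qquad(s,t\in J,\ \zeta\in\cH).
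\end{equation}

\begin{lemma}\label{wronsk}
If $X$ and $Y$ are linearized solutions along $Z$, then $\omega(Y(t),X(t))$ is constant.
\end{lemma}

\begin{proof}
Call this function $g(t)$. By antisymmetry and \eqref{lin},
\begin{align*}
g(t+h)-g(t)&=\omega\big(Y(t+h)-Y(t),X(t+h)\big)-\omega\big(X(t+h)-X(t),Y(t)\big)\\
&=\int_t^{t+h}\Big[E''(Z(\sigma))\big(Y(\sigma),X(t+h)\big)-E''(Z(\sigma))\big(X(\sigma),Y(t)\big)\Big]\dd\sigma .
\end{align*}
Thus $g$ is Lipschitz. Let $t$ be a Lebesgue point of $Y$. The mean of $E''(Z(\sigma))(Y(\sigma),\cdot)$ between $t$ and $t+h$ converges in the norm of $\cH'$ to $E''(Z(t))(Y(t),\cdot)$. Since $X$ is weakly continuous, we obtain
\[
g'(t)=E''(Z(t))\big(Y(t),X(t)\big)-E''(Z(t))\big(X(t),Y(t)\big)=0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{quot}
Let $Z_k$ be orbits on $J$ and let $\varepsilon_k\to0$. Suppose that $Y_k=(Z_k-Z)/\varepsilon_k$ is bounded in $\cH$, uniformly in $k$ and $t$. Then a subsequence of $Y_k$ converges weakly, at every $t\in J$, to a linearized solution along $Z$.
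\end{lemma}

\begin{proof}
By \eqref{H}, the curve $Y_k$ satisfies \eqref{lin} with $E''(Z(\sigma))$ replaced by
\[
B_k(\sigma)=\int_0^1E''\big(Z(\sigma)+\theta\varepsilon_kY_k(\sigma)\big)\dd\theta .
\]
Since $Z(J)$ is compact and $E''$ is continuous, $B_k\to E''(Z)$ uniformly on $J$. For each $\zeta$, the functions $\omega(Y_k(\cdot),\zeta)$ are therefore uniformly bounded and uniformly Lipschitz. By Ascoli's theorem we may assume that they converge uniformly for $\zeta$ in a countable dense set.

The functionals $\omega(\cdot,\zeta)$ are dense in $\cH'$, because their common kernel is $\{0\}$. Hence $Y_k(t)$ has a weak limit $Y(t)$ for every $t$, and $Y$ is weakly continuous. Dominated convergence gives \eqref{lin}.
\end{proof}

Fix $z_*\in\cH$, let $r,\tau,\Lambda$ be as in \eqref{lip}, and write $B_\rho=B(z_*,\rho)$. By \eqref{cont} there are $0<r_2<r_1<r$ and $0<2\tau_2<\tau_1<\tau$ such that
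\begin{equation}\label{balls}
S(t)B_{r_1}\subset B_r\quad(|t|\le\tau_1),\qquad S(t)B_{r_2}\subset B_{r_1}\quad(|t|\le2\tau_2).
\end{equation}

\begin{prop}\label{dual}
For $z_0,z_1\in B_{r_1}$ and $|T|\le\tau_1$,
\[
|S(T)z_1-S(T)z_0|_-\le\Lambda\,|z_1-z_0|_- .
\]
\end{prop}

\begin{proof}
Let $\|\zeta\|\le1$, $z_\theta=z_0+\theta(z_1-z_0)$ and $g(\theta)=\omega(S(T)z_\theta,\zeta)$. By \eqref{lip}, $g$ is Lipschitz on $[0,1]$. Fix $\theta\in(0,1)$ at which $g$ is differentiable, and let $Z(t)=S(t)z_\theta$ for $t$ between $0$ and $T$. We apply Lemma \ref{quot} twice.

First take the orbits $S(t)z_{\theta+\varepsilon_k}$. Their difference quotients are bounded by \eqref{lip}. We obtain a linearized solution $Y$ with
\[
Y(0)=z_1-z_0,\qquad\omega(Y(T),\zeta)=g'(\theta).
\]
Next take the orbits $S(t-T)(Z(T)+\varepsilon_k\zeta)$. We have $Z(T)\in B_r$ and $Z(t)=S(t-T)Z(T)$, so \eqref{lip} bounds their difference quotients by $\Lambda$. We obtain a linearized solution $X$ with
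\[
X(T)=\zeta,\qquad\|X(0)\|\le\Lambda .
\]
By Lemma \ref{wronsk}, $g'(\theta)=\omega(z_1-z_0,X(0))$. Hence $|g'(\theta)|\le\Lambda|z_1-z_0|_-$ for almost every $\theta$. Integrate in $\theta$ and take the supremum over $\zeta$.
\end{proof}

\subsection{Conservation of the charges}

We prove Theorem \ref{abstract}(i). We may assume $t_0=0$, and we take $z_*=\Phi(0)$ above. Since $\Phi$ is norm continuous at $0$, we can decrease $\tau_2$ so that $\Phi(s)\in B_{r_2}$ for $s\in J:=I\cap[-\tau_2,\tau_2]$. For $\|\zeta\|\le1$ put
\[
Q(s)=\cQ_{\zeta,s}(\Phi(s))=\omega\big(S(-s)\Phi(s),\zeta\big),\qquad s\in J .
\]
Let $s,s+h\in J$. Then $S(-s)\Phi(s)=S(-s-h)S(h)\Phi(s)$. By \eqref{balls}, both $\Phi(s+h)$ and $S(h)\Phi(s)$ lie in $B_{r_1}$. We apply Proposition \ref{dual}, and then \eqref{H} to $\Phi$ and to the orbit issued from $\Phi(s)$:
\begin{equation}\label{key}
\begin{aligned}
|Q(s+h)-Q(s)|&\le\Lambda\,\big|\Phi(s+h)-S(h)\Phi(s)\big|_-\\
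&\le\Lambda\left|\int_0^h\big\|E'(\Phi(s+\sigma))-E'(S(\sigma)\Phi(s))\big\|_{\cH'}\dd\sigma\right| .
\end{aligned}
\end{equation}
The integrand is bounded, so $Q$ is Lipschitz. The integrand is also at most
\[
\big\|E'(\Phi(s+\sigma))-E'(\Phi(s))\big\|_{\cH'}+\big\|E'(\Phi(s))-E'(S(\sigma)\Phi(s))\big\|_{\cH'} .
\]
The integral of the first term is $o(h)$ if $s$ is a Lebesgue point of $E'\circ\Phi$. The integral of the second term is $o(h)$ for every $s$, because orbits are norm continuous. So $Q'=0$ almost everywhere, and $Q$ is constant.

As $\zeta$ is arbitrary, $S(-s)\Phi(s)=\Phi(0)$ for all $s\in J$. Thus $\Phi$ is an orbit on $J$.

The relation ``$t-s\in D(\Phi(s))$ and $\Phi(t)=S(t-s)\Phi(s)$'' is an equivalence relation between times. By connectedness, a curve which is locally an orbit on an interval is an orbit on the whole interval. This gives the second assertion of (i).\qed

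\subsection{Study of the singular times}

Theorem \ref{abstract}(ii) follows from (i) and the next lemma, which does not use the Hamiltonian structure.

\begin{lemma}\label{baire}
Let $S$ be a flow on a Hilbert space satisfying \eqref{cont}, and let $\Phi$ be a weakly continuous curve on a compact interval $I$ satisfying \eqref{N}. Suppose that $\Phi$ is an orbit near each time at which it is norm continuous. Then $\Phi$ is an orbit on $I$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of times at which $\Phi$ is not norm continuous. By assumption $\Sigma$ is closed, and $\Phi$ is an orbit on every interval contained in $I\setminus\Sigma$. Suppose that $\Sigma\ne\emptyset$.

The function $\|\Phi\|$ is bounded and lower semicontinuous on the compact set $\Sigma$. By Baire's theorem, its restriction to $\Sigma$ is continuous at some $t_0\in\Sigma$. Weak convergence together with convergence of the norms implies strong convergence. So the restriction of $\Phi$ to $\Sigma$ is norm continuous at $t_0$.

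Now let $t_k\to t_0$ with $t_k\in I\setminus\Sigma$. Among the points of $\Sigma$ in the closed segment from $t_0$ to $t_k$, let $c_k$ be the one nearest to $t_k$. Then $\Phi$ is an orbit from $t_k$ to $c_k$, with $c_k$ excluded. By \eqref{N} this orbit extends to $c_k$, and by weak continuity its value there is $\Phi(c_k)$. Therefore
\[
\Phi(t_k)=S(t_k-c_k)\Phi(c_k).
\]
We have $t_k-c_k\to0$ and $\Phi(c_k)\to\Phi(t_0)$ in norm. By \eqref{cont}, $\Phi(t_k)\to\Phi(t_0)$ in norm. So $\Phi$ is norm continuous at $t_0$, which contradicts $t_0\in\Sigma$.
\end{proof}

\subsection{Return to the wave equation}

We prove the Main Theorem in the settings (A) and (B). Let $\varphi$ be a weak solution and let $S$ be the flow of Proposition \ref{local}.

When $\Omega=\R^n$ and $m=0$, the form $\omega$ is not continuous on $\cE$. A translation removes this difficulty. Fix one value $\bar z$ of $\Phi$, and put
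\[
\cH=H^1_0(\Omega)\times L^2(\Omega),\qquad\tilde E(z)=E(\bar z+z),\qquad\tilde S(t)z=S(t)(\bar z+z)-\bar z,
\]
where $H_0^1$ carries its inhomogeneous norm. Then $(\cH,\omega,\tilde E)$ is a Hamiltonian system.

By \eqref{L2}, the curve $\Phi-\bar z$ is weakly continuous in $\cH$, and it is norm continuous in $\cH$ exactly where $\Phi$ is norm continuous in $\cE$. By density, \eqref{H} holds for all $\zeta\in\cH$. The same applies to the orbits of $\tilde S$. The difference $w$ of two strong solutions satisfies
\[
\|w(t)\|_{L^2}\le\|w(0)\|_{L^2}+|t|\sup\|\partial_tw\|_{L^2},
\]
so $\tilde S$ is a Lipschitz flow of the system. Hence Theorem \ref{abstract} applies to $\Phi-\bar z$.

\medskip\noindent\emph{Proof of (ii).} This is Theorem \ref{abstract}(i). It shows in particular that the solutions constructed in the papers cited below are orbits of $S$, whichever Strichartz norms those papers use.

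\medskip\noindent\emph{Proof of (i).} For $\lambda>0$, every element of $\cE$ is the Cauchy datum of a solution in $C(\R;\cE)$. This is proved in \cite{SS,Ka} for $\R^n$ with $m=0$, in \cite{Na} for $m>0$, and in \cite{BLP} for the setting (B). Thus $D(z)=\R$ for all $z$, and Theorem \ref{abstract}(ii) applies.

\medskip\noindent\emph{Proof of (iii).} Duyckaerts, Kenig and Merle \cite{DKM} prove that a maximal solution of $\Box u=u^5$ in $\R^3$ with finite final time $T_+$ satisfies
\[
\limsup_{t\to T_+}\Big(\|\nabla u(t)\|_{L^2}^2+\tfrac12\|\partial_tu(t)\|_{L^2}^2\Big)\ge\|\nabla W\|_{L^2}^2 .
\]
Together with time reversal, this gives \eqref{N} under the assumption of (iii). So $\Phi$ is an orbit.

For the last assertion let $\delta>0$ and $\mu(t)=t^{-2}$. Krieger, Schlag and Tataru \cite{KST} construct a finite energy solution on an interval $(0,t_1]$ which has the form $\varphi=\mu^{1/2}W(\mu x)+\eta$ in the cone $|x|\le t$, where
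\[
\lim_{t\to0}\int_{|x|\le t}\big(|\nabla\eta|^2+|\partial_t\eta|^2\big)\dd x=0,\qquad
\int_{|x|\ge t}\big(|\nabla\varphi|^2+|\partial_t\varphi|^2\big)\dd x<\delta .
\]
The time derivative of $\mu^{1/2}W(\mu x)$ has squared $L^2$ norm $O(t)$ on $|x|\le t$. Hence
\[
\limsup_{t\to0}\|\Phi(t)\|_\cE^2\le\|\nabla W\|_{L^2}^2+\delta,
\]
and $\varphi$ is a weak solution on $[0,t_1]$. It is not norm continuous at $0$, because $\int_{|x|\le t}|\nabla\varphi|^2\to\|\nabla W\|^2_{L^2}$. So on every interval $[0,t_2]$ it differs from the strong solution with data $\Phi(0)$. If $t_2$ is small, both solutions have squared norm less than $\|\nabla W\|_{L^2}^2+2\delta$ there.\qed

\appendix
\section{Appendix: High Dimensions}

We prove part (i) of the Main Theorem in the setting (C), so $n\ge7$, $m=0$ and $\lambda>0$. Now $p<2$ and \eqref{strich} is not available. A \emph{strong solution} is here a solution with
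\[
\Phi\in C_t\cE\cap L^{q_0}_{\rm loc}\big(\dot B^{1/2}_{q_0,2}\times\dot B^{-1/2}_{q_0,2}\big),\qquad q_0=\frac{2(n+1)}{n-1}.
\]
By the theorem of Shatah and Struwe \cite{SS}, strong solutions exist globally for all data in $\cE$, are unique, and conserve $E$. They define a flow $S$ with $D(z)=\R$.

This flow satisfies \eqref{cont}. Indeed, let $t_k\to0$ and $z_k\to z_*$. By energy conservation and \eqref{H}, $S(t_k)z_k$ converges weakly to $z_*$, and its energy converges to $E(z_*)$. The potential energy is weakly lower semicontinuous, so $\limsup\|S(t_k)z_k\|_\cE\le\|z_*\|_\cE$. Hence the convergence is strong.

By Lemma \ref{baire}, it remains to prove the following.

\begin{lemma}
A weak solution which is norm continuous at $t_0$ is a strong solution on a neighbourhood of $t_0$ in $I$.
\end{lemma}

\begin{proof}
Let $P_N$, $N\in2^{\mathbb Z}$, be the Littlewood--Paley projections. Write $\varphi_N=P_N\varphi$ and $\varphi_{\le N}=\sum_{L\le N}\varphi_L$. Implicit constants depend only on $n$ and $\lambda$.

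\smallskip\noindent\emph{Step 1: exponents.}
Call $(q,r)$ admissible if $2\le q\le\infty$, $2\le r<\infty$ and $\frac2q+\frac{n-1}r\le\frac{n-1}2$. Put $\rho(q,r)=\frac n2-\frac nr-\frac1q$ and $\alpha=p-1=\frac4{n-2}\in(0,1)$. We use the admissible pairs $(q_1,r_1)$, $(2,r_2)$, $(2,r_3)$ given by
\[
\frac1{q_1}=\frac{1-\alpha}2,\qquad\frac1{r_1}=\frac12-\frac{1-\alpha}{n-1},\qquad
r_2=\frac{2(n-1)}{n-4},\qquad r_3=\frac{2(n-1)}{n-3}.
\]
The corresponding values of $\rho$ are
\[
\rho_1=(1-\alpha)\rho_3>0,\qquad\rho_2=1+\frac3{2(n-1)}>1,\qquad\rho_3=\frac12+\frac1{n-1}>\frac12 .
\]
A direct computation gives
\begin{equation}\label{expo}
\frac12=\frac1{q_1}+\frac\alpha2,\qquad\frac1{r_3'}=\frac1{r_1}+\frac\alpha{r_2},\qquad
\rho_3+(\rho_1-1)+\alpha(\rho_2-1)=0 .
\end{equation}
For an interval $J\subset I$ put $\|F\|_{*,J}=\|F\|_{L^2(J;L^{r_3'})}$ and
\begin{align*}
a_N(J)&=N^{1-\rho_1}\|\varphi_N\|_{L^{q_1}(J;L^{r_1})}+N^{1-\rho_2}\|\varphi_N\|_{L^2(J;L^{r_2})},\\
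d_N(J)&=N^{\rho_3}\|P_Nf(\varphi)\|_{*,J}.
\end{align*}
For admissible $(q,r)$ and $t_1\in J$, the Strichartz estimates of Keel and Tao \cite{KT} give
\begin{equation}\label{KT}
N^{-\rho(q,r)}\|(N\varphi_N,\partial_t\varphi_N)\|_{L^q(J;L^r)}\lesssim\|P_N\Phi(t_1)\|_\cE+d_N(J).
\end{equation}
Bernstein's inequality gives
\begin{equation}\label{bern}
a_N(J)\lesssim\big((N|J|)^{1/q_1}+(N|J|)^{1/2}\big)\sup_J\|P_N\Phi\|_\cE .
\end{equation}

\smallskip\noindent\emph{Step 2: the interaction.}
Let $G_M=f(\varphi_{\le M})-f(\varphi_{\le M/2})$. At each time, $f(\varphi)=f(\varphi_{\le N})+\sum_{M>N}G_M$ in $L^{(p+1)/p}$. Moreover
\[
|\nabla f(\varphi_{\le N})|\lesssim|\nabla\varphi_{\le N}|\,|\varphi_{\le N}|^\alpha,\qquad
|G_M|\lesssim|\varphi_M|\big(|\varphi_{\le M}|^\alpha+|\varphi_{\le M/2}|^\alpha\big).
\]
Put $A_M(J)=\sup_{L\le M}a_L(J)$. Since $\rho_2>1$, we have $\|\varphi_{\le M}\|_{L^2(J;L^{r_2})}\lesssim M^{\rho_2-1}A_M(J)$. We use $\|P_Ng\|_{*,J}\lesssim N^{-1}\|\nabla g\|_{*,J}$ for $g=f(\varphi_{\le N})$, together with H\"older's inequality and \eqref{expo}. This yields
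\begin{align}
d_N(J)&\lesssim A_N(J)^\alpha\sum_{L\le N}\Big(\frac LN\Big)^{\rho_1}a_L(J)+\sum_{M>N}\Big(\frac NM\Big)^{\rho_3}M^{\rho_3}\|G_M\|_{*,J},\label{d}\\
M^{\rho_3}\|G_M\|_{*,J}&\lesssim A_M(J)^\alpha a_M(J).\label{G}
\end{align}

\smallskip\noindent\emph{Step 3: induction on the length of the intervals.}
Let $\delta>0$ be small. By continuity at $t_0$, there are $N_0$ and a compact interval $I_0$, a neighbourhood of $t_0$ in $I$, such that $\|P_N\Phi(t)\|_\cE\le\delta$ for $N>N_0$ and $t\in I_0$. By \eqref{bern}, after shrinking $I_0$ we also have $a_N(I_0)\le\delta$ for $N\le N_0$. For $K\ge1$ define
\[
a(K)=\sup\{a_N(J):\ N\in2^{\mathbb Z},\ J\subset I_0,\ N|J|\le K\}.
\]
By \eqref{bern}, $a(1)\lesssim\delta$. Cutting intervals in two gives $a(2K)\le2a(K)$.

Let $N>N_0$, $N|J|\le K$ and $M>N$. Cut $J$ into $M/N$ equal intervals $J'$. Each satisfies $M|J'|\le K$, so $A_M(J')\le a(K)$. We apply \eqref{G} on each $J'$ and sum the squares:
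\[
M^{\rho_3}\|G_M\|_{*,J}\lesssim(M/N)^{1/2}a(K)^{1+\alpha}.
\]
Since $\rho_3>1/2$ and $\rho_1>0$, both sums in \eqref{d} converge, and $d_N(J)\lesssim a(K)^{1+\alpha}$. By \eqref{KT} there is $C_0\ge1$, independent of $K$ and $\delta$, such that
\[
a(1)\le C_0\delta,\qquad a(K)\le C_0\delta+C_0\,a(K)^{1+\alpha}.
\]
Take $\delta$ so small that $(4C_0\delta)^{1+\alpha}\le\delta$. If $a(K)\le2C_0\delta$, then $a(2K)\le4C_0\delta$, and the last inequality improves this to $a(2K)\le2C_0\delta$. By induction, $a_N(I_0)\le2C_0\delta$ for all $N$.

\smallskip\noindent\emph{Step 4: summation over the frequencies.}
Write $a_N=a_N(I_0)$, $d_N=d_N(I_0)$ and $c_N=\|P_N\Phi(t_0)\|_\cE$. Then $(c_N)\in\ell^2$. Applying \eqref{KT}, \eqref{d} and \eqref{G} on the whole of $I_0$ gives
\[
a_N\lesssim c_N+d_N,\qquad d_N\lesssim\delta^\alpha\sum_M\min\Big(\frac MN,\frac NM\Big)^{\rho_1}a_M .
\]
Thus $a\le Cc+\mathcal Ka$, where $\mathcal K$ is a positive operator. If $\delta$ is small, $\mathcal K$ has norm at most $1/2$ on both $\ell^\infty$ and $\ell^2$. Since $a\in\ell^\infty$ by Step 3, iteration gives $a\le C\sum_{j\ge0}\mathcal K^jc$. So $a$ and $d$ belong to $\ell^2$.

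Each $P_N\Phi$ is continuous in $\cE$, by the equation. Hence \eqref{KT} with $(q,r)=(\infty,2)$ gives $\Phi\in C(I_0;\cE)$. For $(q,r)=(q_0,q_0)$ we have $\rho=1/2$, and \eqref{KT} with Minkowski's inequality gives the required Besov bound.
\end{proof}

\end{document}
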